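# The Lawson–Yau conjecture fails on every negatively curved manifold of dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold of dimension $n\ge3$ that admits a metric of negative curvature. We construct two such metrics on $M$ for which the harmonic map homotopic to the identity is not injective. This settles the Lawson–Yau conjecture and Yau's Problem 111 in the remaining dimensions 3, 4 and 5. On every such $M$ we also construct a harmonic homeomorphism that is not a diffeomorphism, answering a question of Gabai. Finally, for every $n\ge3$ we find a diffeomorphism of $S^{n-1}$ whose harmonic extension to $\mathbb H^n$ is not injective.

## 1. Introduction

A homotopy equivalence between closed negatively curved manifolds is homotopic to a unique harmonic map [ES, Har]. Lawson and Yau conjectured that this map is a diffeomorphism. Problem 111 of Yau's list [Y] asks whether it is at least injective when it is homotopic to a diffeomorphism.

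### Known results

- For surfaces the conjecture is true (Schoen–Yau [SY1], Sampson [Sa]).
- Farrell and Jones [FJ] disproved it using exotic spheres. Farrell, Jones and Ontaneda [FJO] found non-injective harmonic homotopy equivalences in every dimension $n\ge6$.
- Farrell, Ontaneda and Raghunathan [FOR] answered Problem 111 negatively for $n\ge6$, on certain arithmetic hyperbolic manifolds. Farrell and Ontaneda [FO3] extended this to certain Gromov–Thurston branched covers.
- For $n>10$, Farrell and Ontaneda [FO1] found harmonic maps that are limits of diffeomorphisms but are not diffeomorphisms. They conjectured that such maps exist for all $n\ge6$, and left open whether one can be a homeomorphism [FO2, §2.3]. Gabai asked whether a harmonic homeomorphism between negatively curved manifolds must be a diffeomorphism (see [FO1]).
- Every quasiconformal map of $S^{n-1}$ has a harmonic quasi-isometric extension to $\mathbb H^n$ [Ma, LM, BH1]. Harmonic quasi-isometries of pinched Hadamard surfaces are injective [BH2]. Euclidean harmonic extensions of sphere homeomorphisms need not be injective [La].

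The closed counterexamples above come from exotic smooth or PL structures. They need high dimension and specially chosen manifolds. To my knowledge, none was known in dimension 3, 4 or 5, and no non-injective harmonic quasi-isometry of $\mathbb H^n$ was known in any dimension.

### New results

For negatively curved metrics $g,h$ on a closed connected manifold $M$, let $u_{g,h}:(M,g)\to(M,h)$ be the harmonic map homotopic to the identity.

A smooth map homotopic to the identity has an equivariant lift to the universal cover, which is proper and of degree one. We say that the map **folds** if the Jacobian of this lift is negative somewhere. By degree theory, a map that folds is not injective, and every sufficiently $C^0$-close smooth map also folds.

**Theorem A.** *Let $(M,g_0)$ be any closed negatively curved manifold of dimension $n\ge3$, and let $U\subset M$ be open and nonempty. There are negatively curved metrics $g,h$, equal to $g_0$ outside $U$ and arbitrarily $C^0$-close to $g_0$, such that $u_{g,h}$ folds. Both are joined to $g_0$ by paths of negatively curved metrics. If $g_0$ is hyperbolic, one can take $g=g_0$.*

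Thus, on a closed manifold admitting negative curvature, all the maps $u_{g,h}$ are diffeomorphisms if and only if the manifold is a surface.

**Theorem B.** *Every $M$ as in Theorem A has negatively curved metrics $g,h$ such that $u_{g,h}$ is a homeomorphism and a $C^\infty$ limit of diffeomorphisms, but is not a diffeomorphism. If $M$ is hyperbolic, $g$ can be the hyperbolic metric.*

**Theorem C.** *For every $n\ge3$ there is a smooth diffeomorphism of $S^{n-1}$, isotopic to the identity, whose harmonic quasi-isometric extension $\mathbb H^n\to\mathbb H^n$ has negative Jacobian somewhere. In particular, the extension is not injective.*

The target metric in Theorem A has very negative curvature on a small set. On large manifolds we can also keep the curvature pinched.

**Theorem D.** *For $n\ge3$ and $0<\epsilon<1$ there is $R_0$ with the following property. Let $(M^n,g)$ be closed, with curvature in $(-1-\epsilon,-1+\epsilon)$, and suppose it contains an isometric copy of a hyperbolic ball of radius $R_0$. Then there are metrics $h,h'$, joined to $g$ through metrics with curvature in the same interval, such that $u_{g,h}$ and $u_{h',g}$ fold.*

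By residual finiteness, Theorem D applies to a finite cover of every closed hyperbolic manifold. It also applies to pinched Gromov–Thurston manifolds whose hyperbolic part contains such a ball.

The idea behind Theorem A is as follows. A slight excess of cone angle along a short geodesic makes the harmonic map squeeze a small ball into a thin needle around that geodesic. The normal components of the map then satisfy a Jacobi equation. With at least two normal directions, a small change of curvature can twist the Jacobi fields until their determinant changes sign. Section 3 carries out the twist in a model equation, Section 4 builds the needle, and Section 5 combines them. Section 6 proves Theorem B. Sections 7 and 8 prove Theorems C and D by an independent argument.

## 2. Preliminaries

We use the standard theory of harmonic maps into nonpositively curved targets: solvability and uniqueness of the Dirichlet problem [Ham], interior gradient estimates, and elliptic regularity. The map $u_{g,h}$ depends continuously on $(g,h)$ in the $C^\infty$ topology [Sa, EL]. Harmonic maps between real-analytic metrics are real-analytic [Mo].

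Write $\tau(f)$ for the tension field of $f$. Suppose $u,f$ map into a Hadamard manifold of curvature at most $-\kappa^2$, with $u$ harmonic, and put $d=\operatorname{dist}(u,f)$. The second variation of distance (see [SY2]) gives, in the sense of distributions,

$$\Delta d\ge-|\tau(f)|+\kappa\tanh(\kappa d/2)\,|df^\perp|^2. \tag{1}$$

Here $\perp$ denotes the component normal to the geodesic from $f(x)$ to $u(x)$.

**Lemma 1.** *Fix a closed negatively curved $(M^n,g)$ with $n\ge3$, a nonempty open set $O$, and $\kappa>0$. Let $h$ have curvature at most $-\kappa^2$, and let $f:(M,g)\to(M,h)$ be homotopic to the identity. Assume $h=g$ and $f=\mathrm{id}$ on $O$. Put*

$$\theta=\sup_x\int_M\operatorname{dist}_g(x,y)^{2-n}|\tau(f)|(y)\,dy.$$

*If $\theta\le\theta_0$, then $\operatorname{dist}_h(u_{g,h},f)\le C\theta$. The positive constants $\theta_0,C$ do not depend on $h$ or $f$.*

*Proof.* The distance $d$ between the equivariant lifts is a function on $M$. By (1), $\Delta d+|\tau(f)|$ is a positive measure that dominates $\kappa\tanh(\kappa d/2)$ on $O$. Its mass is $\int|\tau(f)|\le C\theta$.

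Let $\bar d$ be the mean of $d$. The Green function of $M$ lies between $-C$ and $C\operatorname{dist}^{2-n}$. Hence $d\le\bar d+C\theta$ and $\|d-\bar d\|_{L^1}\le C\theta$. Since also $\int_O\tanh(\kappa d/2)\le C\theta$, we get $\tanh(\kappa\bar d/2)\le C\theta$. For small $\theta$ this gives $\bar d\le C\theta$. ∎

For a symmetric 2-tensor $k$, put $S(k)=k-\frac12(\operatorname{tr}_gk)g$. The operator $S$ is invertible when $n\ge3$. The stress–energy identity [BE] is

$$\operatorname{div}_gS(f^*h)=\langle\tau(f),df\rangle_h. \tag{2}$$

Its left side is linear in $h$. We will use this to remove a gluing error by a local change of the target metric, in the spirit of Corvino [Co].

**Lemma 2.** *Let $B\subset\mathbb H^n$ be a ball, $A\Subset B$ an open annulus, and $A'\subset A$ a compact set. Suppose $k$ has compact support in $B$ and $\operatorname{div}S(k)$ is supported in $A'$. Then there is a symmetric tensor $k'$, supported in a fixed compact subset of $A$, with $\operatorname{div}S(k')=\operatorname{div}S(k)$. Moreover $k'\to0$ in $C^\infty$ as $\operatorname{div}S(k)\to0$ in $C^\infty$.*

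*Proof.* In the Klein model, $\Gamma^i_{jl}=\delta^i_j\partial_l\phi+\delta^i_l\partial_j\phi$ for a function $\phi$. For symmetric $S^{ij}$ it follows that

$$e^{2\phi}\sqrt{\det g}\ \nabla_jS^{ij}=\partial_j\big(e^{2\phi}\sqrt{\det g}\ S^{ij}\big).$$

So it suffices to treat the Euclidean divergence $f_i$ of a compactly supported symmetric tensor. It satisfies $\int f_i=0$ and $\int(x_jf_i-x_if_j)=0$.

By the Poincaré lemma with compact supports, a function of integral zero with compact support in $A$ is the divergence of a field with compact support in $A$. The field can be chosen to depend linearly and continuously on the function. Write $f_i=\partial_jP_{ij}$ in this way. The skew part of $P$ has integral zero, so $\frac12(P_{ij}-P_{ji})=\partial_lR_{ijl}$ with $R$ skew in $i,j$. The Belinfante symmetrization

$$P_{ij}-\partial_l(R_{ijl}-R_{ilj}-R_{jli})$$

is symmetric and has divergence $f_i$. ∎

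## 3. Folding in a model equation

From now on $m=n-1\ge2$. Write $\xi=(\xi_1,\xi')\in\mathbb R\times\mathbb R^m$. Fix a smooth cutoff $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\Lambda>0$ put

$$Q(t)=\Lambda\sqrt{\Lambda^2+t^2},\qquad K(t)=Q''(t)=(1+t^2/\Lambda^2)^{-3/2}.$$

Let $j\ge1$ be the even solution of $j''=Kj$ with $j(0)=1$.

**Lemma 3.** *For $\lambda>0$, every positive solution of $\Delta w=\lambda K(\xi_1)w$ on $\mathbb R^N$ depends only on $\xi_1$.*

*Proof.* By the Harnack inequality and interior estimates, $\nabla\log w$ is bounded. Fix a unit vector $e\perp e_1$ and let $b=\sup\partial_e\log w$. Translate along a maximizing sequence, normalize, and pass to a limit. This gives a positive solution of $\Delta\tilde w=\tilde K\tilde w$, where $\tilde K$ is zero or a translate of $\lambda K$.

The function $b\tilde w-\partial_e\tilde w$ is a nonnegative solution that vanishes at the origin, so it vanishes identically. Hence $\hat w=e^{-b\,\xi\cdot e}\tilde w$ satisfies $\Delta\hat w=(\tilde K-b^2)\hat w$. If $b\ne0$, then $\hat w>0$ and $\Delta\hat w\le-b^2\hat w/2$ on arbitrarily large balls. This is impossible, because the first Dirichlet eigenvalues of these balls tend to zero. So $b=0$. Apply this to $\pm e$. ∎

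**Lemma 4.** *For every $\eta>0$ there are $\Lambda,L$ and smooth $m\times m$ matrix functions $J(t),P(t)$ such that:*

1. *$J''=(KI+P)J$, where $P$ is symmetric and $|P|\le\eta$;*
2. *$P=0$ and $J=jI$ for $|t|\ge L$, and $K\ge3/4$ on $[-L,L]$;*
3. *$\det J(0)<0$.*

*Proof.* We first do this with $K$ replaced by $1$ and $j$ by $\cosh$. On a long interval centered at $0$ take $P=0$ and

$$J=\tfrac12(e^tI+e^{-t}C_0),\qquad C_0=\operatorname{diag}(-2,-\tfrac12,1,\dots,1).$$

Then $\det J(0)<0$, whereas $\det C_0>0$. Outside this interval $J$ will be invertible, and we define $P=J''J^{-1}-I$.

Far to the right, use a cutoff to replace $C_0$ by $I$. Far to the left, cut off the term $e^tI$. In both transitions $P$ is diagonal and as small as we wish.

It remains to turn $\frac12e^{-t}C_0$ into $\frac12e^{-t}I$ as $t$ decreases. Symmetric matrices generate the Lie algebra $\mathfrak{gl}_m$, so their exponentials generate $GL_m^+$. Write $C_0^{-1}=e^{S_N}\cdots e^{S_1}$ with $S_i$ symmetric, and put $C_i=e^{S_i}C_{i-1}$. On successive long intervals take

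$$J=\tfrac12e^{-t}e^{\sigma(t)S_i}C_{i-1},$$

where $\sigma$ moves slowly from $0$ to $1$ as $t$ decreases. Then $J''J^{-1}=(\sigma'S_i-I)^2+\sigma''S_i$ is symmetric and close to $I$. Finally restore the term $e^tI$ with a cutoff. We obtain $|P|<\eta/2$, and $J=(\cosh t)I$ for $|t|\ge L-1$, for some $L$.

As $\Lambda\to\infty$, we have $K\to1$ and $j\to\cosh$ in $C^2[-L,L]$. Take $\Lambda$ large, interpolate between the scalar functions $\cosh$ and $j$ on $L-1\le|t|\le L$, and absorb the differences into $P$. ∎

For $F\in C_c^\infty(\mathbb R\times\mathbb R^m)$ and $W:\mathbb R^n\to\mathbb R^m$, put

$$\mathcal N(W)=\Delta W-K(\xi_1)W-\nabla_WF(\xi_1,W),\qquad W_0(\xi)=j(\xi_1)\xi'.$$

**Proposition 5.** *For every $\eta\in(0,1/4)$ there are $\Lambda$ and $F$, with $|D_W^2F|\le\eta$ and $K\ge3/4$ on $\operatorname{supp}F$, and a smooth map $W$, such that:*

1. *the map $\xi\mapsto(\xi_1,W(\xi))$ has negative Jacobian somewhere;*
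2. *there are $D_i\in C_c^\infty(\mathbb R^n,\mathbb R^m)$ with $W_0+D_i=W$ on $\{|\xi|\le i\}$ and*

$$\theta_i:=\sup_\xi\int|\xi-\omega|^{2-n}\,|\mathcal N(W_0+D_i)|(\omega)\,d\omega\longrightarrow0.$$

*Proof.* Take $J,P$ from Lemma 4 and let $b=\max_{[-L,L]}|J|$. For a large parameter $R$, set

$$F(t,W)=\tfrac12\,\zeta\!\left(\frac{|W|}{bR}\right)\langle P(t)W,W\rangle.$$

Then $|D_W^2F|\le C\sup|P|$, with $C$ depending only on $\zeta$ and $m$. So we can arrange $|D_W^2F|\le\eta$ for all $R$. Kato's inequality now gives, for any two smooth maps,

$$\Delta|W_1-W_2|\ge\tfrac12K|W_1-W_2|-|\mathcal N(W_1)-\mathcal N(W_2)|. \tag{3}$$

*Existence of $W$.* The equation $\mathcal N(W)=0$ is the Euler–Lagrange equation of a convex functional. Solve it on large balls with boundary values $W_0$. By (3), $|W-W_0|$ is bounded by the Newtonian potential of $|\mathcal N(W_0)|$, and $\mathcal N(W_0)$ has compact support. In the limit we obtain a smooth entire solution $W=W_0+D$ with $|D|=O(|\xi|^{2-n})$.

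*Proof of (1).* Compare $W$ with

$$W^\sharp=\big[jI+\zeta(|\xi'|/R)(J-jI)\big]\xi',$$

where $j$ and $J$ are evaluated at $\xi_1$. The error $\mathcal N(W^\sharp)$ is supported in $\{|\xi_1|\le L,\ R\le|\xi'|\le CR\}$ and is bounded by $CR$, with $C$ independent of $R$. The function $\phi=|W-W^\sharp|$ tends to zero at infinity. Since $K\ge3/4$ on the support of the error, (3) and the maximum principle give $\phi\le CR$.

On $\{|\xi'|<R\}$ we have $\Delta\phi\ge K\phi/2$. Let $\gamma_R$ solve $\Delta\gamma_R=K\gamma_R/2$ on $\{|\xi|<R/2\}$ with boundary value $1$. As $R\to\infty$, these functions decrease to a bounded nonnegative entire solution. If that limit were positive, Lemma 3 would make it a bounded strictly convex function of $\xi_1$. So the limit is zero. Comparison with translates of $\gamma_R$ gives

$$|W(0,\xi')-J(0)\xi'|\le CR\,\gamma_R(0)=o(R)\qquad(|\xi'|\le R/2).$$

Fix $R$ large. Then $W(0,\cdot)$ has degree $-1$ about $0$ on this ball, which proves (1).

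*Proof of (2).* Put $D_i=\zeta(|\xi|/i)D$. Outside a compact set, $\Delta D=KD$. For large $i$, the error $\mathcal N(W_0+D_i)$ is therefore supported in $\{i\le|\xi|\le2i\}$ and bounded by $C(i^{-1}|\nabla D|+i^{-2}|D|)$. On this annulus, interior estimates give $|\nabla D|\le Ci^{2-n}$, and Caccioppoli's inequality gives $\int|\nabla D|^2\le Ci^{2-n}$. So the errors are bounded in $L^1$ and tend to zero uniformly. Their Newtonian potentials then tend to zero uniformly. ∎

## 4. A harmonic map that produces a needle

Fix the data of Proposition 5 for a small $\eta=\eta(n)$, to be specified in §5.1.

### 4.1. Reduction to a hyperbolic ball

Take normal coordinates for $g_0$ at a point $p\in U$. Let $g_H$ be the hyperbolic metric written in the same normal coordinates, so that $g_H-g_0=O(|x|^2)$. Choose a logarithmic cutoff $\chi_0$ with small support, equal to $1$ near $p$, for which $|x||\nabla\chi_0|+|x|^2|\nabla^2\chi_0|$ is small.

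For $0\le\lambda\le1$, the curvature tensor of $g_0+\lambda\chi_0(g_H-g_0)$ on the support of $\chi_0$ is as close as we wish to

$$(1-\lambda\chi_0)R_{g_0}(p)+\lambda\chi_0R_{g_H}(p).$$

These metrics are therefore negatively curved. Let $g$ be the one with $\lambda=1$. It is hyperbolic near $p$, and it equals $g_0$ if $g_0$ is hyperbolic. The domain metric $g$ is now fixed.

### 4.2. The target metric

If $\psi$ is a function on a domain in $\mathbb R^n$ with $|\nabla\psi|<1$, put $h_\psi=|dy|^2-d\psi^2$. This is the metric of the graph of $\psi$ in Minkowski space. By the Gauss equation,

$$R(X,Y,Y,X)=-\frac{\psi_{XX}\psi_{YY}-\psi_{XY}^2}{1-|\nabla\psi|^2}. \tag{4}$$

So $h_\psi$ is negatively curved when $D^2\psi>0$. Its Christoffel symbols are $\Gamma^l_{ab}=-\psi_l\psi_{ab}/(1-|\nabla\psi|^2)$. Hence

$$\tau(u)=\Delta u-\mu\,\nabla\psi(u),\qquad\mu=\frac{\psi_{ab}(u)\langle\nabla u^a,\nabla u^b\rangle}{1-|\nabla\psi(u)|^2}. \tag{5}$$

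If $u$ is harmonic and $\psi$ is convex, then $\mu=\Delta(\psi\circ u)\ge0$.

The function $\psi_0=\sqrt{1+|y|^2}$ gives the hyperbolic metric. Choose coordinates near $p$ in which $g=h_{\psi_0}$ on a neighborhood of $\bar B_{5a}\subset U$. Here $B_\sigma=\{|x|<\sigma\}$ and $a<1$. If $f$ is homogeneous of degree $d$ in these coordinates, then

$$\Delta_gf=\Delta_{\rm Eucl}f+d(d+n-1)f. \tag{6}$$

Write domain points as $x=(x_1,x')$ and target points as $(t,V)$. Put $s=|x'|$ and $v=|V|$. Given a small $\varepsilon>0$, choose exponents with

$$1<\beta<\alpha<2,\qquad\alpha(\alpha+n-3)<q:=(n-2)(1+\varepsilon^2/2).$$

For small $r>0$, put $\rho=r^\beta$ and

$$\psi=\psi_0+\chi\cdot\Big(\varepsilon\sqrt{\rho^2+v^2}+\varepsilon^{-1}\rho\,Q(t/r)\Big),\qquad h_1=h_\psi. \tag{7}$$

Here $\chi$ is a fixed radial cutoff, supported in $B_a$ and equal to $1$ on $B_{a/2}$. **We will fix $\varepsilon$ first and then let $r\to0$.** In any statement about $\varepsilon\to0$, the parameter $r$ is understood to be small depending on $\varepsilon$. Note that $r^2\ll\rho\ll r$.

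The function in parentheses in (7) is convex and has $C^1$ norm $O(\varepsilon)$ on $B_a$. Hence $D^2\psi\ge D^2\psi_0-C\varepsilon I$. For small $\varepsilon$, the curvature of $h_1$ has a uniform negative upper bound. Linear interpolation from $\psi_0$ to $\psi$ joins $g$ to $h_1$ through negatively curved metrics. Also $h_1=g$ outside $B_a$, and $h_1\to g$ uniformly as $\varepsilon\to0$.

Let $u=(t,V):(\bar B_{5a},g)\to(\mathbb R^n,h_1)$ be the harmonic map equal to the identity on the boundary. It minimizes energy, so its energy is bounded. By the Bochner formula, $|du|\le C$ on $B_{4a}$ with $C$ independent of $\varepsilon$ and $r$, and similarly on every compact subset of $B_{5a}$.

As $\varepsilon\to0$, every limit of these maps minimizes the hyperbolic energy with identity boundary values. Therefore

$$u\to\mathrm{id}\quad\text{in }C^0_{\rm loc}(B_{5a})\text{ and in }C^\infty_{\rm loc}(B_{5a}\setminus\bar B_a). \tag{8}$$

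### 4.3. Extension to $M$

Interpolate between $u$ and the identity on $\{5a/2\le|x|\le7a/2\}$, and extend by the identity. This gives a map $\bar u:M\to M$. By (2) and (8), the form $\operatorname{div}S(\bar u^*h_1-g)$ is supported in that region and is $C^\infty$-small. Lemma 2 provides a $C^\infty$-small tensor $k'$, supported in $A=\{2a<|x|<4a\}$, such that $S(k')$ has the same divergence.

For small $\varepsilon$, the map $\bar u$ embeds $A$, and no point outside $A$ maps into $\bar u(\operatorname{supp}k')$. Set $h_2=h_1-\bar u_*k'$. On $A$ we have $\operatorname{div}S(\bar u^*h_2)=0$ and $d\bar u$ is invertible. By (2),

$$\bar u:(M,g)\to(M,h_2)\quad\text{is harmonic}.$$

The segment from $h_1$ to $h_2$ consists of negatively curved metrics. On $B_a$ we have $\bar u=u$ and $h_2=h_1$.

### 4.4. Behavior at the origin

By uniqueness, $u$ commutes with the reflection in the first coordinate and with $O(m)$. Thus $t$ is odd in $x_1$, and $V=w\,x'$ for a smooth invariant function $w$. In particular $u(0)=0$ and $v\le Cs$ on $B_{4a}$. Choose $r_0<a/2$, independent of $\varepsilon$, with $u(B_{2r_0})\subset B_{a/2}$. We will decrease $r_0$ once more in Step 3.

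**Proposition 6.** *Fix $\varepsilon$ sufficiently small. There are a constant $c\ge1/2$, a sequence $r\to0$, and numbers $\delta=\delta(r)>0$ with $\delta/\rho\to0$, such that the maps*

$$\Phi_r(\xi)=\left(\frac{t(r\xi/c)}r,\ \frac{V(r\xi/c)}\delta\right)$$

*converge in $C^\infty_{\rm loc}(\mathbb R^n)$ to $\Phi_\infty(\xi)=(\xi_1,W_0(\xi))$.*

*Proof.* **Step 1: $V$ is small.** By (5), $\Delta V=\Pi V$ with $\Pi=\mu\psi_v/v\ge0$. Let $V_2=wx_2$ be the component of $V$ in the $x_2$ direction. The maximum principle on the half ball $\{x_2>0\}$ gives $V_2\ge0$. So $w\ge0$ and $v=ws$.

On the $(n-2)$-spheres where $x_1$ and $s$ are constant, $du$ multiplies tangent vectors by $v/s$. In these directions $D^2\psi$ equals $\psi_v/v$. All other contributions to $\mu$ are nonnegative, so $\mu\ge(n-2)v\psi_v/s^2$. At points of $B_{r_0}$ where $v\ge\rho$ we have $\psi_v\ge\varepsilon/\sqrt2$, and hence

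$$\Delta v=(n-2)\frac v{s^2}+\mu\psi_v\ge q\frac v{s^2}.$$

Put $b=s^\alpha+sx_1^2$. By (6), off the axis $\{s=0\}$,

$$\Delta b-q\frac b{s^2}=\big(\alpha(\alpha+n-3)-q\big)s^{\alpha-2}+(n-2-q)\frac{x_1^2}s+O(s).$$

This is negative on a ball $B_{r_*}\subset B_{r_0}$ whose radius is independent of $r$. On $\partial B_{r_*}$ we have $b\ge r_*^2s$, so $v\le C_1b$ there with $C_1$ independent of $r$.

At a positive interior maximum of $v-\rho-C_1b$ we would have $v>\rho$, $s>0$, and

$$0\ge\Delta(v-C_1b)\ge q(v-C_1b)/s^2>0,$$

which is absurd. Therefore $v\le\rho+C_1b$ on $B_{r_*}$.

Put $r_1=\rho^{1/\alpha}$, so that $r/r_1\to0$. We have shown that $v\le C\rho$ on $B_{r_1}$. On the half ball $B_{r_1}\cap\{x_2>0\}$, the function $V_2$ is subharmonic and vanishes on the flat face. Comparison with a harmonic function gives

$$v\le C\rho\,s/r_1\quad\text{on }B_{r_1/2}. \tag{9}$$

**Step 2: compactness.** Put $T(\xi)=t(r\xi)/r$, $Z(\xi)=V(r\xi)/\rho$ and $\hat\mu=r^2\mu/\rho$. The rescaled domain metrics converge smoothly to the Euclidean metric. We have $T(0)=0$ and $|\nabla T|\le C$. By (9), $Z\to0$ locally uniformly. In the rescaled metric the equations are

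$$\Delta Z=\hat\mu\,\psi_V,\qquad\Delta T=(\rho/r)\hat\mu\,\psi_t,$$

$$(1-|\nabla\psi|^2)\hat\mu=\rho\,\psi_{VV}(\nabla Z,\nabla Z)+2r\,\psi_{tV}(\nabla T,\nabla Z)+\frac{r^2}\rho\psi_{tt}|\nabla T|^2. \tag{10}$$

As functions of $(T,Z)$, the coefficients converge smoothly on compact sets:

$$\begin{gathered}\psi_V\to\frac{\varepsilon Z}{\sqrt{1+|Z|^2}},\qquad\rho\,\psi_{VV}\to\varepsilon D^2\sqrt{1+|Z|^2},\\ \psi_t\to0,\qquad r\psi_{tV}\to0,\qquad\frac{r^2}\rho\psi_{tt}\to\varepsilon^{-1}K(T).\end{gathered} \tag{11}$$

In particular $|\Delta Z|\le C|Z|(1+|\nabla Z|^2)$ on any fixed ball. Let $d$ be the distance to the boundary of that ball, and put $z=\sup|Z|$ and $N=\sup d|\nabla Z|$. The interior gradient estimate for the Poisson equation, in its multiplicative form, gives

$$N\le Cz+C\big(z\sup d^2|\Delta Z|\big)^{1/2}\le Cz(1+N).$$

Since $z\to0$, we get $N\to0$. So $\hat\mu$ is locally bounded, and elliptic regularity bounds all derivatives of $T$ and $Z$. Thus $Z\to0$ smoothly. Along a subsequence, $T$ converges smoothly to an entire Lipschitz harmonic function that is odd in $\xi_1$. This limit is $c\,\xi_1$ for some constant $c$, and

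$$\hat\mu\to\varepsilon^{-1}c^2K(c\xi_1). \tag{12}$$

**Step 3: $c\ge1/2$.** In this step, constants $C$ are independent of $\varepsilon$, $r$ and $r_0$. Since $\mu=\Delta(\psi\circ u)$ and $\psi\circ u$ is uniformly Lipschitz, we have $\int_{B_\sigma}\mu\le C\sigma^{n-1}$ for $\sigma\le2r_0$. On $B_{r_0}$,

$$|\Delta t|=\mu|\psi_t|\le\mu\Big(C|x|+\frac{\Lambda\rho}{\varepsilon r}\Big).$$

On $B_r$, Step 2 gives $|\Delta t|=o(1/r)$.

Write $f^H$ for the harmonic function on $B_{r_0}$ with the same boundary values as $f$. Green's formula, summed over dyadic annuli, gives

$$|\nabla(t-t^H)(0)|\le C\int_{B_{r_0}}|x|^{1-n}|\Delta t|\le Cr_0+C\frac{\Lambda\rho}{\varepsilon r}\log\frac1r+o(1)=Cr_0+o(1).$$

Since $\Delta x_1=nx_1$, we have $\partial_1(x_1^H)(0)=1+O(r_0^2)$. Also

$$|\nabla(t^H-x_1^H)(0)|\le Cr_0^{-1}\sup_{B_{r_0}}|t-x_1|.$$

Choose $r_0$ small, and then use (8) to choose $\varepsilon$ small. We obtain $c=\lim\partial_1t(0)\ge1/2$.

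**Step 4: the profile of $V$.** The function $w$ depends only on $(x_1,s)$. Regard it as a smooth $O(m+2)$-invariant function on a ball in $\mathbb H^{n+2}$, using the same coordinate model. The equation $\Delta(wx_2)=\Pi wx_2$ becomes

$$\Delta_{\mathbb H^{n+2}}w=\Delta_gw+\frac2sw_s+2x\cdot\partial w=(\Pi-n)w.$$

As $w\ge0$ and $w\not\equiv0$, we have $w>0$. By (11) and (12),

$$r^2\Pi=\hat\mu\,\rho\psi_v/v\to c^2K(c\xi_1).$$

By the Harnack inequality, a subsequence of $w(r\xi/c)/w(0)$ converges smoothly to a positive solution of $\Delta w_\infty=K(\xi_1)w_\infty$ on $\mathbb R^{n+2}$. It is even in $\xi_1$ and equals $1$ at the origin. By Lemma 3 it is $j(\xi_1)$.

Take $\delta=rw(0)/c$. Then $\delta/\rho\to0$ because $\nabla Z(0)\to0$. ∎

## 5. Proof of Theorem A

Fix $\varepsilon$ small enough for Section 4, and so that $\bar u$ moves points by less than $r_0/2$ in our coordinates. Let $r\to0$ along the sequence of Proposition 6. If some $\bar u$ folds, take $h=h_2$ and we are done. Assume therefore that every $\bar u$ has nonnegative Jacobian. Define

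$$h=h_2+k,\qquad k=2(\delta/r)^2F(t/r,V/\delta)\,dt^2.$$

Recall that $\delta\ll\rho\ll r$.

### 5.1. The metric $h$ is negatively curved

On $\operatorname{supp}k$ we have $|\nabla\psi|=O(\rho/r+\delta/\rho)$ and $|D^2\psi|=O(1/\rho)$. So $h_2$ tends to the Euclidean metric there, and

$$|\partial h_2|=O\Big(\frac1r+\frac\delta{\rho^2}\Big),\quad|k|=O\Big(\frac{\delta^2}{r^2}\Big),\quad|\partial k|=O\Big(\frac\delta{r^2}\Big),\quad|\partial^2k|\le\frac{C_n\eta+o(1)}{r^2}. \tag{13}$$

In coordinates, the covariant curvature tensor is a constant linear combination of second derivatives of the metric, plus terms of the form $h^{-1}\,\partial h\,\partial h$. By (13), the quantities $|\partial k||\partial h_2|$, $|\partial k|^2$ and $|k||\partial h_2|^2$ are all $o(r^{-2})$. Adding $\lambda k$, for $0\le\lambda\le1$, therefore changes the curvature tensor by at most $(C_n\eta+o(1))r^{-2}$.

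On the other hand, on $\operatorname{supp}k$,

$$D^2\psi\ge\operatorname{diag}\Big(\frac{3\rho}{4\varepsilon r^2},\ (1-o(1))\frac\varepsilon\rho I_m\Big).$$

The product of the two smallest eigenvalues on the right is $(3/4-o(1))r^{-2}$. By (4), $R_{h_2}(X,Y,Y,X)\le-1/(2r^2)$ for Euclidean orthonormal $X,Y$.

Choose $\eta=\eta(n)$ at the outset so that $C_n\eta<1/4$. Then for small $r$, all the metrics $h_2+\lambda k$ have curvature at most $-\kappa^2$ on $M$, with $\kappa>0$ independent of $r$.

### 5.2. The preimage of the perturbation

The map $\Phi_\infty$ is a diffeomorphism of $\mathbb R^n$. Choose an open ball $\mathcal B$ with $\operatorname{supp}F\subset\Phi_\infty(\mathcal B)$. For small $r$, the map $\Phi_r$ embeds $\bar{\mathcal B}$, preserves orientation there, and satisfies $\operatorname{supp}F\subset\Phi_r(\mathcal B)$. We claim that

$$\bar u^{-1}(\operatorname{supp}k)\subset(r/c)\bar{\mathcal B}. \tag{14}$$

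Suppose $x$ violates this. Then $x\in B_{r_0}$. On $B_{r_0}$ the map $\bar u=u$ is real-analytic, because $\psi$ is analytic on $B_{a/2}$. Its Jacobian is therefore positive on a dense subset of $B_{r_0}$. Using such points near $x$, we find an open set of values having one regular preimage near $x$ and another in $(r/c)\mathcal B$. This is impossible for a map of degree one with nonnegative Jacobian.

### 5.3. An almost harmonic map that folds

Fix $i$, and write $\ell=r/c$ and $x=\ell\xi$. Define $f:M\to M$ by

$$f(x)=\big(t(x),\ V(x)+\delta D_i(\xi)\big)$$

near the origin, and $f=\bar u$ elsewhere. By (14), its tension $\tau_h(f)$ vanishes outside a bounded set of $\xi$ that is independent of $r$. We claim that, uniformly on this set,

$$\frac{\ell^2}\delta\,\tau_h(f)\longrightarrow\big(0,\ \mathcal N(W_0+D_i)\big). \tag{15}$$

First compute the tension with respect to $h_2$, using (5). Let $\mu_f$ be the quantity $\mu$ for the map $f$. By (10) and (11), along $f$ we have

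$$\ell^2\mu_f/\rho\to\varepsilon^{-1}K(\xi_1),\qquad\rho\psi_v/v\to\varepsilon.$$

So the $V$-component of $\ell^2\delta^{-1}\tau_{h_2}(f)$ tends to $(\Delta-K)(W_0+D_i)$.

Since $u$ is harmonic, the $t$-component of $\tau_{h_2}(f)$ is $\mu\psi_t(u)-\mu_f\psi_t(f)$. Passing from $u$ to $f$ changes $Z$ by $O(\delta/\rho)$ in $C^1$. By (10) and (11), it changes $\hat\mu\psi_t$ by $o(\delta/\rho)$. So this component is $o(\delta/r^2)$.

Now add $k$. By (13), the change in the inverse metric contributes $O(|k||\partial h_2|)=o(\delta/r^2)$ to the tension. The Christoffel symbols of the first kind change as follows:

$$\Gamma_{V,tt}\text{ by }-\frac\delta{r^2}\nabla_WF,\qquad\Gamma_{t,tV}\text{ by }O\Big(\frac\delta{r^2}\Big),\qquad\Gamma_{t,tt}\text{ by }O\Big(\frac{\delta^2}{r^3}\Big).$$

We have $|\nabla t|\to c$ and $h^{-1}\to I$, and the gradient of the $V$-component of $f$ is $O(\delta/r)$. So only the first change survives in the limit. It contributes $-\nabla_WF(\xi_1,W_0+D_i)$, which proves (15).

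Apply Lemma 1 with $O=M\setminus\bar B_{5a}$. By (15) and a change of variables,

$$\operatorname{dist}_h(u_{g,h},f)\le C\delta\,(\theta_i+o(1)),$$

with $C$ independent of $i$ and $r$.

Use the coordinates $\xi$ in the domain and $(t/r,V/\delta)$ in the target. Take a fixed small ball on which $(\xi_1,W(\xi))$ is an orientation-reversing embedding. For large $i$, the map $u_{g,h}$ is within $C\theta_i+o(1)$ of $(\xi_1,W(\xi))$ on this ball. Choose $i$ large and then $r$ small. Then $u_{g,h}$ has degree $-1$ on the ball about some value, so it folds.

We have joined $g_0$ successively to $g$, $h_1$, $h_2$ and $h$ through negatively curved metrics. Each change is supported in $U$ and can be made arbitrarily $C^0$-small. This proves Theorem A. ∎

## 6. Proof of Theorem B

**Lemma 7.** *A real-analytic map $u:M\to M$ of a closed manifold that is a uniform limit of homeomorphisms is a homeomorphism.*

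*Proof.* The map is onto. Let $E=u^{-1}(y)$. This compact real-analytic set is triangulable [Ło], so it is a retract of some neighborhood $N$.

Choose concentric small balls $B\Subset B'$ about $y$ with $u^{-1}(B')\subset N$. For a homeomorphism $u_i$ sufficiently close to $u$, we have $E\subset u_i^{-1}(B)\subset N$. Since $u_i^{-1}(B)$ is contractible, the inclusion $E\to N$ is null-homotopic. Hence $E$ is contractible.

By Borel–Haefliger [BoH], a nonempty compact real-analytic set of dimension $d$ has a nonzero fundamental class in $H_d(E;\mathbb Z/2)$. So $d=0$ and $E$ is a point. Thus $u$ is a continuous bijection of a compact manifold. ∎

We now use the first-degeneration argument of [FO1], but with analytic metrics. Fix a real-analytic structure on $M$, using the hyperbolic one if $M$ is hyperbolic. Theorem A gives a path of pairs of negatively curved metrics, from a pair of equal metrics to a pair whose harmonic map folds.

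Analytic metrics are $C^\infty$-dense, and both negative curvature and folding are open conditions. So we may replace the path by a polygonal path $(g_\lambda,h_\lambda)$, $0\le\lambda\le1$, with analytic vertices. We keep the two initial metrics equal, and we keep $g_\lambda$ constant in the hyperbolic case.

The maps $u_\lambda=u_{g_\lambda,h_\lambda}$ are analytic and vary continuously in $C^\infty$. The set of $\lambda$ for which $u_\lambda$ is a diffeomorphism is open, contains $0$, and omits $1$. At the first $\lambda$ outside this set, $u_\lambda$ is a limit of diffeomorphisms but is not a diffeomorphism. By Lemma 7 it is a homeomorphism. ∎

## 7. Proof of Theorem C

We use the following theorem of Benoist and Hulin [BH1, Theorem 1.1 and Proposition 3.5].

> **(BH)** A quasi-isometric map between Hadamard manifolds with curvature in $[-b^2,-a^2]$, where $a>0$, lies within bounded distance of a unique harmonic map. The distance is bounded in terms of $a$, $b$, the dimensions and the quasi-isometry constants.

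The plan is to let the boundary map degenerate to rank $m-1$. Such a limit can be approached with either orientation. If no extension had negative Jacobian, a limiting Jacobian would have to vanish identically, and we show that it cannot.

### 7.1. Extending degenerate boundary maps

Use the upper half-space $\mathbb H^n=\{(x,y):x\in\mathbb R^m,\ y>0\}$. With hyperbolic gradients and Laplacian, a map $(X,Y)$ into a hyperbolic upper half-space is harmonic exactly when

$$\mathcal LX=0,\qquad\mathcal LY=-\frac{|\nabla X|^2+|\nabla Y|^2}Y,\qquad\text{where }\mathcal L=\Delta-2\langle\nabla\log Y,\nabla\,\cdot\,\rangle. \tag{16}$$

We need one elementary fact.

> **(P)** A bounded continuous subharmonic function $d\ge0$ with $d\le Cy$ vanishes identically.

Indeed, $d$ tends to zero along all but one of the geodesic rays from any point. Apply the mean value inequality on large spheres.

Consider maps $\varphi=A+b:\mathbb R^m\to\mathbb R^m$, where $A\ne0$ is linear, $b$ is bounded together with all its derivatives, and $\inf|D\varphi|>0$. Norms of matrices are Hilbert–Schmidt norms. Put $c=|D\varphi|/\sqrt m$ and $c_A=|A|/\sqrt m$. Following Li and Tam [LT], define the approximate extension

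$$f_\varphi(x,y)=\big(Ax+\zeta(y)b(x),\ y\,[c_A+\zeta(y)(c(x)-c_A)]\big).$$

Substitution in (16) gives $|\tau(f_\varphi)|\le Cy$, and $\tau(f_\varphi)=0$ for $y\ge2$. Also

$$\Delta\frac y{1+y}\le-\frac y{(1+y)^2}.$$

Solve the Dirichlet problem with data $f_\varphi$ on an exhaustion by balls, and apply (1) with this barrier. In the limit we obtain a harmonic map $u_\varphi$ with

$$\operatorname{dist}(u_\varphi,f_\varphi)\le C\min(y,1). \tag{17}$$

By (P), only one harmonic map satisfies an estimate of this form. It has the following properties.

**(a)** In a family with uniform bounds in the hypotheses on $\varphi$, the map $u_\varphi$ depends continuously on $\varphi$ in $C^\infty_{\rm loc}$. This follows from (17), compactness and uniqueness.

**(b)** As $y\to0$, the difference between the Euclidean differential of $u_\varphi$ and $\operatorname{diag}(D\varphi(x),c(x))$ tends to zero uniformly in $x$. To see this, translate, and dilate domain and target by $1/y$. Along any sequence, the maps $f_\varphi$ subconverge to the corresponding linear map. By (17) and interior estimates, the maps $u_\varphi$ converge smoothly to the same limit.

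**(c)** If a closed hyperbolic half-space contains all vertical lines over $\varphi(\mathbb R^m)$, it contains the image of $u_\varphi$. This is (P), applied to the distance from $u_\varphi$ to the half-space.

### 7.2. Linearization

Write $x=(z,s)\in\mathbb R^{m-1}\times\mathbb R$. Let $p(z,s)$ be obtained from $z$ by adding a nonzero, $C^1$-small, compactly supported smooth function to its first coordinate. Then $(p,s)$ is a compactly supported diffeomorphism of $\mathbb R^m$, and $|Dp|$ is not constant.

For $G\in\{\pm\cos z_i,\pm\sin z_i\}$ and $\delta,\kappa\in[0,1]$, put

$$\varphi_{\delta,\kappa}(z,s)=\big(p,\ \delta G(p)+\kappa s\big).$$

These maps satisfy the hypotheses of §7.1 uniformly. For $\kappa>0$ they are orientation-preserving bi-Lipschitz diffeomorphisms.

**Proposition 8.** *For some $G$, some $\delta$ and some $\kappa>0$, the extension of $\varphi_{\delta,\kappa}$ has negative Jacobian somewhere.*

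*Proof.* Suppose not. By (a), the Jacobians are also nonnegative when $\kappa=0$. Write the extension of $\varphi_{\delta,0}$ as $(X_\delta,\delta W_\delta,Y_\delta)$, where $X_\delta\in\mathbb R^{m-1}$. Write the extension of $\varphi_{0,0}$ as $(X,0,Y)$.

**Step 1: the limit $\delta\to0$.** By (c), $|W_\delta|\le1$. For $o=(z_0,\delta G(z_0))$, each of the two inequalities

$$\pm\big(s-\delta G(z_0)-\delta\,DG(z_0)(z-z_0)\big)\le\tfrac\delta2\big(|(z,s)-o|^2+y^2\big)$$

defines a hyperbolic half-space. It contains the vertical lines over the graph of $\delta G$, because $|D^2G|\le1$. Apply (c) and take $z_0=X_\delta$. This gives

$$|W_\delta-G(X_\delta)|\le2\delta^2+Y_\delta^2/2.$$

Each $W_\delta$ is bounded by $1$ and solves the linear equation in (16) with $Y_\delta$ in place of $Y$. So a subsequence converges smoothly, as $\delta\to0$, to a function $W$ with

$$\mathcal LW=0,\qquad|W|\le1,\qquad|W-G(X)|\le Y^2/2. \tag{18}$$

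The Jacobian of $(X,W,Y)$ is nonnegative. By uniqueness, replacing $G$ by $-G$ replaces $W_\delta$ by $-W_\delta$ and leaves $X_\delta,Y_\delta$ unchanged. Therefore

$$\operatorname{Jac}(X,W,Y)\equiv0. \tag{19}$$

**Step 2: $W$ is an explicit function of $(X,Y)$.** Translate in the variable $s$ towards $+\infty$. By (a), $(X,Y)$ converges to $(z,c_0y)$, where $c_0^2=(m-1)/m$. By (18), every limit of translates of $W$ is a bounded solution of

$$\Delta_xW+W_{yy}-\frac{m+1}yW_y=0$$

that tends uniformly to $G(z)$ as $y\to0$. Such a solution is unique, by the maximum principle and the fact that $|x|^2+y^2$ solves the same equation. Separation of variables shows that it is $G(z)k(c_0y)$, where $k$ is the bounded solution of

$$(m-1)\Big(k''-\frac{m+1}Yk'\Big)=mk,\qquad k(0)=1. \tag{20}$$

Explicitly, $k(c_0y)$ is a multiple of $y^\nu$ times the decaying modified Bessel function of order $\nu=(m+2)/2$.

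By (b), the matrix $\partial(X,Y)/\partial(z,y)$ is invertible when $y$ is small. By (17), $Y$ is comparable to $y$ everywhere, and $X-z$ is bounded for $y\le1$. Consider a fiber of $(X,Y)$ with $Y$ sufficiently small. On this fiber $s$ is a local coordinate, and $(z,y)$ stays in a compact subset of $\{y>0\}$. So each component of the fiber extends to $s=+\infty$. By (19), $W$ is constant along each component. Letting $s\to+\infty$, we conclude that

$$W=G(X)\,k(Y)\quad\text{for all sufficiently small }y.$$

**Step 3: a contradiction.** We now know that $\mathcal L\big(e^{\sqrt{-1}X_i}k(Y)\big)=0$ for small $y$ and each $i$. Expand this using (16), divide by the exponential, take real parts, and sum over $i=1,\dots,m-1$. The result is

$$\Big(k+(m-1)\frac{k'}Y\Big)|\nabla X|^2=(m-1)\Big(k''-\frac{k'}Y\Big)|\nabla Y|^2.$$

Equation (20) can be rewritten as

$$(m-1)\Big(k''-\frac{k'}Y\Big)=m\Big(k+(m-1)\frac{k'}Y\Big).$$

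This analytic function of $Y$ is not identically zero. Otherwise $k$ would have the form $a+bY^2$, so it would be constant by boundedness, contradicting (20).

It follows that $|\nabla X|^2=m|\nabla Y|^2$ on an open set, and hence everywhere by analyticity. Now (16) gives $\Delta Y=-(m-1)|\nabla Y|^2/Y$, which says that $Y^m$ is harmonic.

We have $0<Y^m\le Cy^m$, and the Poisson kernel $y^m$ is a minimal positive harmonic function on $\mathbb H^n$. So $Y/y$ is constant. But by (17), $Y/y\to|Dp|/\sqrt m$ as $y\to0$, and $|Dp|$ is not constant. This contradiction proves the proposition. ∎

### 7.3. A smooth diffeomorphism of the sphere

Let $\varphi=\varphi_{\delta,\kappa}$ be given by Proposition 8. By (17), $u_\varphi$ is at bounded distance from the bi-Lipschitz map $(x,y)\mapsto(\varphi(x),y)$.

The map $\varphi$ is $(p,s)$ followed by the time-one maps of the Lipschitz vector fields $(\log\kappa)s\,\partial_s$ and $\delta G(z)\partial_s$. Multiply these fields by $\zeta(|x|/i)$. They remain uniformly Lipschitz. We obtain compactly supported, uniformly bi-Lipschitz diffeomorphisms $\varphi_i$ that converge to $\varphi$ locally uniformly. Each extends to a smooth diffeomorphism of $S^m$ isotopic to the identity.

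By (BH), the harmonic extensions of the $\varphi_i$ are at uniformly bounded distance from the maps $(\varphi_i(x),y)$. By compactness and the uniqueness in (BH), they converge to $u_\varphi$ in $C^\infty_{\rm loc}$. For large $i$ they therefore have negative Jacobian somewhere. They are proper maps of degree one, so they are not injective. This proves Theorem C. ∎

## 8. Proof of Theorem D

We transplant Theorem C using the warping construction of Farrell and Jones [FJ]. Let $\varphi_\lambda$, $0\le\lambda\le1$, be an isotopy from the identity to the diffeomorphism of Theorem C. Let $\sigma$ be the round metric on $S^m$. Choose a smooth function $\gamma:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$.

In polar coordinates $(r,\theta)$ on a hyperbolic ball of radius $3R$ in $M$, define

$$h_\lambda=dr^2+\sinh^2r\,\Big[\big(1-\gamma(r/R-1)\big)\,\varphi_{\lambda\gamma(r)}^*\sigma+\gamma(r/R-1)\,\sigma\Big]\quad\text{for }r\ge1.$$

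For $r\le R$, define $h_\lambda=\Psi_\lambda^*g_{\mathbb H}$, where $\Psi_\lambda(r,\theta)=(r,\varphi_{\lambda\gamma(r)}(\theta))$. The two definitions agree for $1\le r\le R$. We have $h_\lambda=g$ for $r\ge2R$, so $h_\lambda$ extends by $g$ to $M$. Also $h_0=g$, and the $h_\lambda$ are bi-Lipschitz to $g$ with a constant independent of $R$.

The curvature of $h_\lambda$ is $-1$ for $r\le R$. For $R\le r\le2R$, the spheres about the center have shape operator $(\coth r)I+O(1/R)$. Their intrinsic curvature, and the first derivatives of their shape operator, tend to zero as $R\to\infty$. By the Gauss, Codazzi and Riccati equations, the curvature of $h_\lambda$ in this region tends uniformly to $-1$. So the whole path has the required pinching when $R$ is large.

Suppose there were manifolds $(M_i,g_i)$ as in the theorem, with $R=R_i\to\infty$, for which $u_{g_i,h_1}$ does not fold. By (BH), the lifts of these maps are at uniformly bounded distance from the identity. Center them at the chosen balls. A subsequence converges smoothly on compact sets to a harmonic map

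$$u_\infty:(\mathbb H^n,g_{\mathbb H})\to(\mathbb H^n,\Psi_1^*g_{\mathbb H}).$$

This map has nonnegative Jacobian and lies at bounded distance from the identity. Then $\Psi_1\circ u_\infty$ is the harmonic quasi-isometric extension of $\varphi_1$, which contradicts Theorem C. So $h=h_1$ works for all sufficiently large $R$, independently of $M$.

To obtain $h'$, repeat the construction with $\varphi_\lambda^{-1}$ and exchange domain and target. The limit map, precomposed with the inverse of the new $\Psi_1$, is again the harmonic extension of $\varphi_1$. This gives the same contradiction. ∎

The argument of Section 6 applies to these paths as well. So on a hyperbolic manifold as in Theorem D, either metric in Theorem B can be taken to be hyperbolic, and the other to have curvature in $(-1-\epsilon,-1+\epsilon)$.
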